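\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ass}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\mmse}{mmse}

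\title{Convergence of approximate message passing in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
State evolution describes approximate message passing (AMP) on an $N\times N$ gaussian matrix when $N\to\infty$ first and the number of iterations grows afterwards. We treat the opposite order of limits. Suppose that the nonlinearities are smooth, and that state evolution has a limit satisfying two explicit stability conditions. We show that with high probability the iterates converge at fixed $N$ to an exact fixed point, at a geometric rate independent of $N$, and that state evolution is accurate uniformly in time. In particular, Bolthausen's iteration converges to an exact solution of the TAP equations of the Sherrington--Kirkpatrick model throughout the interior of the Almeida--Thouless region. Spectrally initialized AMP for $\mathbb{Z}_2$-synchronization converges for every $\lambda>1$, which was known for large $\lambda$. The proof is a first moment bound, conditional on the AMP iterates, for the number of slope patterns along which the iteration can expand.
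\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
\textbf{Approximate message passing} (AMP) is used both to construct solutions of mean-field equations and as an algorithm in statistics. Its standard theory describes the $k$-th iterate as $N\to\infty$ with $k$ fixed. That theory does not say whether the algorithm converges when it is run on one given matrix. This is the question we address.

For $u,v\in\R^N$ write $\ip{u,v}=N^{-1}\sum_i u_iv_i$, $\|u\|^2=\ip{u,u}$ and $\ip{u}=\ip{\one,u}$. Write $v^*$ for the functional $\ip{v,\cdot}$. Matrices carry the operator norm. Let $W$ be a GOE matrix, with variance $1/N$ off the diagonal and $2/N$ on it. Let $y_1,\ldots,y_N$ be deterministic points of a closed subset of $\R^d$ (the \textbf{side information}), whose empirical law converges in the Wasserstein distance $W_2$ to the law of a random vector $Y$. Let $\theta_i$ and $\Theta$ be the first coordinates of $y_i$ and $Y$. For $\lambda\ge0$ put
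\[
A=W+\lambda\theta\theta^*.
\]
Given functions $f_k(z,y)$, applied coordinatewise, the AMP iteration starts from $z^0=m^{-1}=0$ and sets
\begin{equation}\label{e:amp}
m^k=f_k(z^k,y),\qquad b_k=\ip{f_k'(z^k,y)},\qquad z^{k+1}=Am^k-b_km^{k-1}.
\end{equation}
Primes denote derivatives in $z$. Let $\xi$ be a standard gaussian independent of $Y$. The \textbf{state evolution} starts from $Z_0=0$ and sets
\begin{equation}\label{e:se}
\alpha_k=\E[\Theta f_k(Z_k,Y)],\qquad q_k=\E[f_k(Z_k,Y)^2],\qquad Z_{k+1}=\lambda\alpha_k\Theta+q_k^{1/2}\xi.
\end{equation}
We allow the nonlinearities to become periodic with period two, since this covers rectangular matrices. Subscripts of limiting quantities are read modulo two.

\begin{ass}\label{a:reg}
There are functions $\bar f_0,\bar f_1$ and constants $C_f<\infty$, $\rho_0<1$ as follows. Each $f$ among the $f_k,\bar f_i$ is $C^3$ in $z$, and $f,f',f''$ are jointly continuous. Moreover
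\begin{gather*}
|f(0,y)|\le C_f(1+|y|),\qquad |f'|+|f''|+|f'''|\le C_f,\\
|f_k-\bar f_k|+|f_k'-\bar f_k'|\le C_f\,\rho_0^k\,(1+|z|+|y|).
\end{gather*}
\end{ass}

\begin{ass}\label{a:stab}
Along even and odd $k$, the pair $(\alpha_k,q_k)$ converges to $(\bar\alpha_0,\bar q_0)$ and $(\bar\alpha_1,\bar q_1)$ respectively, with $\bar q_i>0$. Let $\bar Z_i=\lambda\bar\alpha_{i-1}\Theta+\bar q_{i-1}^{1/2}\xi$. With $f=\bar f_i$ evaluated at $(\bar Z_i,Y)$, let
\begin{equation}\label{e:rJ}
\bar b_i=\E f',\qquad r_i=(\E f'^2)^{1/2},\qquad
J_i=\begin{pmatrix}\lambda\E[\Theta^2f']&\E[\Theta f'']\\ \lambda\E[\Theta ff']&\E[f'^2+ff'']\end{pmatrix}.
\end{equation}
Writing $\spr$ for the spectral radius, we require
\[
\rho_*\equiv\max\{r_0r_1,\ \spr(J_0J_1)\}^{1/2}<1.
\]
\end{ass}

We speak of the \textbf{stationary case} if $\bar f_0=\bar f_1$ and the two limits of $(\alpha_k,q_k)$ agree. ``With high probability'' means with probability tending to one as $N\to\infty$.

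\begin{thm}[\textbf{main theorem}]\label{t:main}
Suppose Assumptions~\ref{a:reg} and \ref{a:stab} hold, and let $\max\{\rho_*,\rho_0\}<\rho<1$. There is a constant $C$, independent of $N$, such that with high probability there exist $z^\star_0,z^\star_1\in\R^N$ with
\begin{equation}\label{e:conv}
\|z^k-z^\star_k\|\le C\rho^k\qquad\text{for all }k\ge0.
\end{equation}
These vectors solve exactly the equations
\[
z^\star_{i+1}=A\bar f_i(z^\star_i,y)-\ip{\bar f_i'(z^\star_i,y)}\,\bar f_{i-1}(z^\star_{i-1},y),
\]
and they coincide in the stationary case. Moreover, in probability,
\begin{equation}\label{e:unif}
\sup_{k\ge0}\,W_2\Big(\frac1N\sum_{i\le N}\delta_{(z^k_i,y_i)},\ \mathrm{Law}(Z_k,Y)\Big)\longrightarrow0.
\end{equation}
\end{thm}

\begin{rmk}
Some comments on the hypotheses:
\begin{enumerate}
\item The bound $r_0r_1<1$ is the Almeida--Thouless (AT) condition. It cannot be dropped; see Corollary~\ref{c:sk}. The matrix $J_i$ is the Jacobian of the map \eqref{e:se} in the coordinates $(\alpha,q/2)$. So the second condition says that the limit of state evolution is linearly stable.
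\item No smallness, convexity or monotonicity is required.
\item We do not treat non-gaussian matrices, non-smooth nonlinearities such as soft thresholding, or the boundary case $\rho_*=1$.
\end{enumerate}
\end{rmk}

In the next three statements, \textbf{converges geometrically} means that with high probability a bound of the form \eqref{e:conv} holds, with $C$ and $\rho<1$ independent of $N$.

\begin{cor}[SK model; proved in \S\ref{ss:sk}]\label{c:sk}
Let $\beta,h>0$, and let $q$ solve $q=\E\tanh^2(h+\beta q^{1/2}\xi)$. Consider Bolthausen's iteration: $\mu^{-1}=0$, $\mu^0=q^{1/2}\one$, and
\begin{equation}\label{e:bolt}
\mu^{k+1}=\tanh\big(h+\beta W\mu^k-\beta^2(1-q)\mu^{k-1}\big).
\end{equation}
If $\beta^2\E\cosh^{-4}(h+\beta q^{1/2}\xi)<1$, then $\mu^k$ converges geometrically to an exact solution of the TAP equation
\[
\mu=\tanh\big(h+\beta W\mu-\beta^2(1-q)\mu\big).
\]
The same holds with $q$ replaced by $\|\mu^k\|^2$ in \eqref{e:bolt} and by $\|\mu\|^2$ in the TAP equation. If $\beta^2\E\cosh^{-4}(h+\beta q^{1/2}\xi)>1$, neither iteration converges geometrically.
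\end{cor}

\begin{cor}[$\mathbb Z_2$-synchronization; proved in \S\ref{ss:z2}]\label{c:z2}
Let $\theta\in\{-1,1\}^N$ and $\lambda>1$. Let $z^0$ be a top eigenvector of $A$ with $\|z^0\|^2=\lambda^2(\lambda^2-1)$, and let $m^{-1}=z^0/\lambda$. Run \eqref{e:amp} from this start, with $f_k=\lambda\tanh$. Then $\tanh z^k$ converges geometrically to an exact solution of
\[
\mu=\tanh\big(\lambda A\mu-\lambda^2(1-\|\mu\|^2)\mu\big).
\]
\end{cor}

\begin{cor}[linear regression; proved in \S\ref{ss:reg}]\label{c:reg}
Let $G$ be $M\times p$ with i.i.d.\ $N(0,1/M)$ entries, where $M/p\to a\in(0,\infty)$. One observes $Gx_\circ+w$. Here $x_\circ$ has i.i.d.\ entries from a compactly supported prior that is not a point mass, and $w$ has i.i.d.\ $N(0,\sigma^2)$ entries. For almost every $\sigma>0$, the Bayes AMP iteration \eqref{e:bayes} converges geometrically.
\end{cor}

\subsection{Background and related work}

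\subsubsection{Non-rigorous results from statistical physics}
The TAP equations were introduced in \cite{TAP}, and the AT condition in \cite{AT}. Kabashima \cite{Kab} argued that belief propagation for the SK model is stable exactly when the AT condition holds. Corollary~\ref{c:sk} is a rigorous form of this prediction for the corresponding AMP iteration.

\subsubsection{Rigorous results on state evolution}
Bolthausen \cite{Bol14} showed that the iterates \eqref{e:bolt} are asymptotically Cauchy in the AT region, with $N\to\infty$ taken first. This gives approximate solutions of the TAP equation. It does not give convergence at fixed $N$, or an exact solution near the iterates. AMP for compressed sensing was introduced in \cite{DMM}, and its state evolution was proved in \cite{BM,JM}. The number of iterations covered was raised to $o(\log N/\log\log N)$ in \cite{RV}, and to $N/\mathrm{polylog}\,N$ for certain spiked models in \cite{LW,LFW}. The estimate \eqref{e:unif} gives no rate in $N$, but has no limit on the number of iterations.

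\subsubsection{Rigorous results at fixed $N$}
The closest earlier work is by Celentano, Fan and Mei \cite{CFM}, on $\mathbb Z_2$-synchronization. They show that AMP is asymptotically stable at the TAP solution for every $\lambda>1$. They prove convergence from the spectral start for sufficiently large $\lambda$. Corollary~\ref{c:z2} removes that restriction.

Strong convexity or concavity of a TAP free energy near late AMP iterates is proved for several models in \cite{CFM,Cel,CFLM,Hua}. This produces exact TAP solutions, and shows that descent methods find them. It does not by itself give convergence of AMP, which is not a descent method. We know of no earlier theorem giving convergence of AMP at fixed $N$ up to its stability threshold.

\subsubsection{Conditioning on AMP}
Our starting point is the paper of Bolthausen, Nakajima, Sun and Xu \cite{BNSX}, which builds on \cite{DS,Bol19}. There, moments of the perceptron partition function are computed conditional on a long run of AMP. The conditioning makes the barycenter of the Gibbs measure essentially deterministic, and leaves the remaining disorder gaussian. We use the same idea to count a different kind of object. Conditioning on AMP in order to control a whole neighborhood of a late iterate is due to Celentano \cite{Cel}, who combined it with the Sudakov--Fernique inequality. Our main outside tool is a theorem of Bandeira, Boedihardjo and van Handel \cite{BBvH}. Computing with creation operators, as we do in Section~\ref{s:free}, is standard in free probability; see \cite{Leh}.

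\subsection{Conditional first moment}\label{ss:idea}
From now on we usually omit the argument $y$. The limiting iteration acts on pairs of vectors, through the maps
\begin{equation}\label{e:Phi}
\Phi_i(z,z')=\big(A\bar f_i(z)-\ip{\bar f_i'(z)}\bar f_{i-1}(z'),\ z\big),\qquad \Psi=\Phi_1\circ\Phi_0.
\end{equation}
Pairs carry the norm $(\|z\|^2+\|z'\|^2)^{1/2}$. The main step towards Theorem~\ref{t:main} is the following.

\begin{thm}[local contraction; proved in \S\ref{ss:contr}]\label{t:contr}
Suppose Assumptions~\ref{a:reg} and \ref{a:stab} hold, and let $\rho_*<\rho<1$. There exist $L\in\mathbb N$ and $\epsilon_0>0$ such that, for every sufficiently large even $t$, with high probability $\Psi^L$ is $\rho^{2L}$-Lipschitz on the ball of radius $\epsilon_0$ around $(z^t,z^{t-1})$.
\end{thm}

The radius must not shrink with $N$, because state evolution only brings the iterates within a small constant distance of one another. A ball of constant radius contains points at which a small fraction of the coordinates take arbitrary values, chosen with knowledge of $W$. Linearizing at a single point therefore does not suffice.

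The difference of two trajectories solves a linear recursion. Its coefficients are $A$ and the diagonal matrices $D_k$ of secant slopes of $\bar f_k$. We would like to count, by a first moment, the slope sequences for which this recursion expands. Without conditioning, the slopes depend on $W$ in every coordinate and there are too many sequences. Conditional on the AMP iterates, the slopes are known outside a small set of coordinates, so only $e^{cN}$ patterns remain, with $c$ as small as we wish.

For each pattern the recursion is a linear function of a gaussian matrix, and we compare it with its free model. There the Onsager term $-b_km^{k-1}$ makes the recursion factor into two first-order recursions, which Assumption~\ref{a:stab} shows to be stable.

\subsection*{Organization}
\begin{itemize}
\item Section~\ref{s:cond} describes $W$ conditional on the AMP iterates.
\item Section~\ref{s:free} factorizes the linearized iteration in the free model.
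\item Section~\ref{s:mmt} gives the conditional first moment bound, and proves Theorems~\ref{t:contr} and \ref{t:main}.
\item Section~\ref{s:app} proves the three corollaries.
\end{itemize}
Throughout, $t$ and $L$ are fixed as $N\to\infty$. We write $o(1)$ for a scalar, vector or operator whose norm tends to zero in probability. Constants $C$ depend only on $\lambda$, the law of $Y$, the limits $(\bar f_i,\bar\alpha_i,\bar q_i)$, and the chosen rates. Constants $C_L$ may also depend on $L$. \emph{Neither depends on $t$}, except for the constant in \eqref{e:conv}. We write $\omega(\cdot)$ for a function that vanishes at zero and does not depend on $t$. We use freely that $\|A\|\le C$ with high probability, so that each $\Phi_i$ is Lipschitz on bounded sets, uniformly in $N$.

\section{Conditioning on the AMP iterates}\label{s:cond}

This section has two parts.
\begin{itemize}
\item In \S\ref{ss:dec} we recall gaussian conditioning and state evolution. This material is from \cite{Bol14,BM}; we include short proofs of the form we need.
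\item In \S\ref{ss:ref} we extract an approximate fixed point from the late iterates.
\end{itemize}

\subsection{Gaussian conditioning and state evolution}\label{ss:dec}
Fix $t$ and let $n=t+1$. Let $e^1,\ldots,e^n$ be the Gram--Schmidt orthonormalization of $m^0,\ldots,m^t$. If a vector already lies in the span of its predecessors, we choose a new direction measurably. Let $P_j$ be the projection onto the span of $e^1,\ldots,e^j$, and let $P=P_n$, $P^\perp=I-P$. With $\tilde x^j$ independent standard gaussian vectors, put
\[
x^j=(I-P_j)We^j+P_j\tilde x^j,\qquad X=\sum_{j\le n}x^j(e^j)^*,\qquad W^\circ=P^\perp WP^\perp.
\]
The \textbf{AMP filtration} is $\FF=\sigma(We^j,\tilde x^j:j\le n)$.

\begin{lem}\label{l:dec}
The $x^j$ are i.i.d.\ standard gaussian vectors in $\R^N$. Given $\FF$, the matrix $W^\circ$ has the law of $P^\perp\tilde WP^\perp$, for an independent copy $\tilde W$ of $W$. Moreover
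\begin{equation}\label{e:dec}
W=X+X^*+W^\circ+o(1),
\end{equation}
with an $\FF$-measurable error.
\end{lem}

\begin{proof}
The vector $e^j$ is determined by $We^1,\ldots,We^{j-1}$. Suppose that, given these, the compression of $W$ to the range of $I-P_{j-1}$ is a GOE matrix with off-diagonal variance $1/N$. By rotation invariance, the objects $(I-P_j)We^j$, $\ip{e^j,We^j}$ and $(I-P_j)W(I-P_j)$ are then conditionally independent. They are respectively a standard gaussian vector in the range of $I-P_j$, an $N(0,2/N)$ variable, and a GOE matrix on that range. The first two claims follow by induction. With $u^j=(I-P_j)We^j$ we have exactly
\[
W=W^\circ+\sum_{j\le n}\Big(u^j(e^j)^*+e^j(u^j)^*+\ip{e^j,We^j}\,e^j(e^j)^*\Big).
\]
Since $x^j-u^j=o(1)$, this gives \eqref{e:dec}.
\end{proof}

Let $x_i=(x^1_i,\ldots,x^n_i)$. The empirical law of $(y_i,x_i)$ converges in $W_2$ to that of $(Y,\vec\xi\,)$, where $\vec\xi$ is an independent standard gaussian in $\R^n$. Hence, if $\psi(y,x,a)$ is continuous with at most quadratic growth in $(y,x)$, uniformly for $a$ in a compact set, then
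\begin{equation}\label{e:lln}
\sup_a\Big|\frac1N\sum_{i\le N}\psi(y_i,x_i,a)-\E\psi(Y,\vec\xi,a)\Big|=o(1).
\end{equation}
Because of the supremum we may substitute a random $a$. We do so with the coordinates $a_j=\ip{e^j,m}$ of a vector $m$ in the range of $P$, for which $Xm=\sum_ja_jx^j$. Note also that $X^*X=P+o(1)$.

\begin{lem}[state evolution]\label{l:se}
For $0\le k\le t$,
\[
\|m^k\|^2=q_k+o(1),\qquad b_k=\E f_k'(Z_k,Y)+o(1),\qquad z^{k+1}=\lambda\alpha_k\theta+Xm^k+o(1).
\]
In particular, the $k$-th term of the supremum in \eqref{e:unif} is $o(1)$.
\end{lem}

\begin{proof}
Suppose $z^k=\lambda\alpha_{k-1}\theta+Xm^{k-1}+o(1)$ and $\|m^{k-1}\|^2=q_{k-1}+o(1)$. This holds for $k=0$, with $\alpha_{-1}=q_{-1}=0$. Then \eqref{e:lln} gives the first two claims, and also $\ip{\theta,m^k}=\alpha_k+o(1)$. Together with gaussian integration by parts, it gives $\ip{x^j,m^k}=b_k\ip{e^j,m^{k-1}}+o(1)$. That is, $X^*m^k=b_km^{k-1}+o(1)$. Since $W^\circ m^k=0$, the third claim follows from \eqref{e:dec}.
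\end{proof}

\subsection{The reference point}\label{ss:ref}

\begin{dfn}\label{d:settled}
Let $t$ be even. The iteration is \textbf{$\delta$-settled at time $t$} if with high probability there are $\FF$-measurable vectors $\hat m_0,\hat m_1$ in the range of $P$, with $\|\hat m_i\|^2=\bar q_i$, such that the vectors $\hat z_i=\lambda\bar\alpha_{i-1}\theta+X\hat m_{i-1}$ satisfy
\[
\|\bar f_i(\hat z_i)-\hat m_i\|\le\delta,\qquad \|(z^t,z^{t-1})-(\hat z_0,\hat z_1)\|\le\delta.
\]
In the stationary case we also require $\hat m_0=\hat m_1$. We call $\hat s=(\hat z_0,\hat z_1)$ the \textbf{reference point}.
\end{dfn}

The next lemma uses only the condition $r_0r_1<1$ from the definition of $\rho_*$.

\begin{lem}\label{l:settle}
For each $\delta>0$ there are $\delta'>0$ and $t_0\in\mathbb N$, with the same dependence as the constants $C$, such that the following holds. Suppose that for $t-t_0\le k\le t$,
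\[
|\alpha_k-\bar\alpha_k|+|q_k-\bar q_k|\le\delta',\qquad |f_k-\bar f_k|\le\delta'(1+|z|+|y|).
\]
Then the iteration is $\delta$-settled at time $t$. In particular this holds for all large even $t$.
\end{lem}

\begin{proof}
Let $\tilde m^k$ be $m^k$ rescaled to have squared norm $\bar q_k$. By Lemma~\ref{l:se}, for $t-t_0<k\le t$,
\begin{equation}\label{e:tildem}
z^k=\lambda\bar\alpha_{k-1}\theta+X\tilde m^{k-1}+O(\delta')+o(1),\qquad \tilde m^k=\bar f_k(z^k)+O(\delta')+o(1).
\end{equation}
Let $\xi,\xi'$ be standard gaussians with correlation $\varrho$, and let $\phi$ have normalized Hermite coefficients $c_l$. Since $1-\varrho^l\le l(1-\varrho)$,
\begin{equation}\label{e:herm}
\E(\phi(\xi)-\phi(\xi'))^2=2\sum_lc_l^2(1-\varrho^l)\le\E(\xi-\xi')^2\ \E\phi'(\xi)^2.
\end{equation}
Let $j=1$ in the stationary case and $j=2$ otherwise. We combine \eqref{e:tildem}, \eqref{e:lln}, and \eqref{e:herm} applied conditionally on $Y$. For $t-t_0+j<k\le t$ this gives
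\[
\|\tilde m^k-\tilde m^{k-j}\|\le r_k\|\tilde m^{k-1}-\tilde m^{k-1-j}\|+C\delta'+o(1).
\]
Iterating, $\|\tilde m^t-\tilde m^{t-j}\|\le C(r_0r_1)^{(t_0-3)/2}+C\delta'+o(1)$. Take $\hat m_0=\tilde m^t$. Take $\hat m_1=\tilde m^{t-1}$ in general, and $\hat m_1=\tilde m^t$ in the stationary case. The claim now follows from \eqref{e:tildem}.
\end{proof}

\begin{lem}\label{l:avg}
Suppose the iteration is $\delta$-settled. Fix $i$, and abbreviate $\hat m=\hat m_{i-1}$ and $q=\bar q_{i-1}$. In expectations, functions are evaluated at $(\bar Z_i,Y)$.
\begin{enumerate}
\item[(a)] If $\phi$ is continuous with at most linear growth, then
\[
X^*\phi(\hat z_i,y)=q^{-1/2}\E[\xi\phi]\,\hat m+o(1).
\]
\item[(b)] If $\psi$ is continuous and bounded, then
\[
X^*\diag(\psi(\hat z_i,y))X=\E[\psi]\,P+q^{-1}\E[(\xi^2-1)\psi]\,\hat m\hat m^*+o(1).
\]
\item[(c)] Simultaneously for all diagonal $\Delta$ with $\|\Delta\|\le C$ and $\|\Delta\one\|\le\eta$,
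\[
\|\Delta X\|+\|\Delta\theta\|+\|\Delta\hat m_i\|\le\omega(\eta+\delta)+o(1).
\]
\item[(d)] $\|\Phi_i(\hat z_i,\hat z_{i-1})-(\hat z_{i+1},\hat z_i)\|\le C\delta+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from \eqref{e:lln}, on splitting $\vec\xi$ into its component along the coordinate vector of $\hat m$ and an independent remainder.

For (c), any vector $w$ and any $u>0$ satisfy
\[
\|\Delta w\|^2\le u^2\eta^2+C^2\ip{w^2\one\{|w|>u\}}.
\]
Apply this to $w=\theta$, to $w=\bar f_i(\hat z_i)$, and to $w=Xv$ with $\|v\|\le1$. By \eqref{e:lln}, the last term is at most $\omega(1/u)+o(1)$ in each case, uniformly in $v$.

For (d), part (a) and integration by parts give $X^*\hat m_i=\bar b_i\hat m_{i-1}+O(\delta)+o(1)$. Also $\ip{\theta,\hat m_i}=\bar\alpha_i+O(\delta)+o(1)$. So by \eqref{e:dec},
\[
A\hat m_i=\hat z_{i+1}+\bar b_i\hat m_{i-1}+O(\delta)+o(1).
\]
It remains to note that $\ip{\bar f_i'(\hat z_i)}=\bar b_i+o(1)$.
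\end{proof}

\section{The linearized iteration in the free model}\label{s:free}

In this section the iteration is $\eta$-settled at time $t$, and everything is $\FF$-measurable.
\begin{itemize}
\item In \S\ref{ss:pencil} we write the linearized iteration as a block matrix and state the main estimate, Proposition~\ref{p:free}.
\item In \S\ref{ss:ident} we prove the operator identities behind it.
\item In \S\ref{ss:factor} we use them to factorize the block matrix.
\end{itemize}

\subsection{The block matrix}\label{ss:pencil}
Let $T=2L+2$, $\hat D_i=\diag\bar f_i'(\hat z_i)$ and $g_i=\bar f_i''(\hat z_i)$. A sequence $\bD=(D_1,\ldots,D_T)$ of diagonal matrices is \textbf{$\eta$-typical} if, for all $k$,
\[
\|D_k\|\le\max_i\sup|\bar f_i'|,\qquad \|(D_k-\hat D_k)\one\|\le\eta.
\]
Note that $D_k-\hat D_k$ need not be small in operator norm. Fix $\rho_1\in(\rho_*,1)$. Define $\cM=\cM(\bD)$, acting on sequences $v=(v_1,\ldots,v_T)$, by
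\begin{equation}\label{e:M}
(\cM v)_k=v_k-\rho_1^{-1}\big(AD_{k-1}-\hat m_{k-2}g_{k-1}^*\big)v_{k-1}+\rho_1^{-2}\,\bar b_{k-1}D_{k-2}v_{k-2}.
\end{equation}
Terms involving $v_j$ with $j\le0$ are omitted. A bound on $\|\cM^{-1}\|$ that is uniform in $L$ says that solutions of the linearized iteration decay like $\rho_1^k$.

Given $\FF$, write $W^\circ=\sum_\nu\zeta_\nu B_\nu$, with symmetric matrices $B_\nu$ and i.i.d.\ standard gaussians $\zeta_\nu$. Let $l_\nu$ be the creation operators on a full Fock space $\mathcal H$. They satisfy $l_\nu^*l_{\nu'}=\one\{\nu=\nu'\}$, and the $l_\nu+l_\nu^*$ form a free semicircular family. Put $\ell=\sum_\nu B_\nu\otimes l_\nu$. We identify a matrix $Q$ with $Q\otimes1$, and a vector $w$ with the map $\mathcal H\to\mathbb C^N\otimes\mathcal H$ given by $x\mapsto w\otimes x$.

The \textbf{free model} $\cM_\free$ is \eqref{e:M} with $A$ replaced by $A_\free=\E(A\,|\,\FF)+\ell+\ell^*$. By \eqref{e:dec},
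\begin{equation}\label{e:Afree}
A_\free=\cY+\cX^*+o(1),\qquad\text{where}\quad \cX=X+\ell,\quad \cY=\cX+\lambda\theta\theta^*.
\end{equation}

\begin{ppn}\label{p:free}
There is a constant $K$, independent of $L$, as follows. For every $L$ there is $\eta>0$ such that, if the iteration is $\eta$-settled, then with high probability $\cM_\free(\bD)$ is invertible and $\|\cM_\free(\bD)^{-1}\|\le K$ for all $\eta$-typical $\bD$.
\end{ppn}

The proof is given at the end of this section.

\subsection{Operator identities}\label{ss:ident}
Write $U\approx V$ if $\|U-V\|\le\omega(\eta)+o(1)$, uniformly over $\eta$-typical $\bD$. Let
\[
\pi_i=\begin{pmatrix}\theta^*\\ \hat m_i^*\end{pmatrix},\qquad R_k=\cX^*D_k-\hat m_{k-1}g_k^*.
\]

\begin{lem}\label{l:ident}
For some $2\times2$ matrices $Q_k$ and scalars $c_k$, bounded by $C$,
\begin{align}
R_k\cY&\approx\bar b_k,\label{e:i1}\\
\pi_kD_k\cY&\approx J_k\pi_{k-1}, & \cY^*D_k^2\cY&\approx r_k^2+\pi_{k-1}^*Q_k\pi_{k-1},\label{e:i2}\\
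R_k\hat m_k&\approx r_k^2\,\hat m_{k-1}, & R_kR_k^*&\approx r_k^2+c_k\hat m_{k-1}\hat m_{k-1}^*.\label{e:i3}
\end{align}
\end{lem}

\begin{proof}
For any real matrix $Q$,
\[
\ell^*Q\ell=\sum_\nu B_\nu QB_\nu=\E(W^\circ QW^\circ\,|\,\FF)=\frac{\tr(P^\perp Q)}{N}P^\perp+\frac{P^\perp Q^{\mathsf T}P^\perp}{N}.
\]
So $\ell^*\Delta\ell=\ip{\Delta\one}P^\perp+o(1)$, uniformly over bounded diagonal $\Delta$. Taking $Q=ww^*$ gives $\|w^*\ell\|^2\le2\|w\|^2/N$. In particular $X^*\Delta\ell=o(1)$.

Abbreviate $\hat m=\hat m_{k-1}$, $q=\bar q_{k-1}$, $D=D_k$, $g=g_k$ and $f=\bar f_k$. Combining the above with Lemma~\ref{l:avg}(a)--(c) gives two rules:
\begin{align}
\cX^*w&\approx q^{-1/2}\E[\xi\phi]\,\hat m&&\text{if }w\approx\phi(\hat z_k,y),\label{e:ruleA}\\
\cX^*\Delta\cX&\approx\E\psi+q^{-1}\E[(\xi^2-1)\psi]\,\hat m\hat m^*&&\text{for }(\Delta,\psi)=(I,1),\ (D,f'),\ (D^2,f'^2).\label{e:ruleB}
\end{align}
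The first case of \eqref{e:ruleB} shows that $\|\cX\|\le C$. By Lemma~\ref{l:avg}(c), the rule \eqref{e:ruleA} applies to the vectors $g$, $Dg$, $D\theta$, $D^2\theta$ and $D\hat m_k$. Integrating by parts,
\begin{equation}\label{e:stein}
\cX^*D\theta\approx\E[\Theta f'']\,\hat m,\qquad \cX^*D\hat m_k\approx\E[f'^2+ff'']\,\hat m.
\end{equation}
Inner products of these vectors with $\theta$ and $\hat m_k$ are evaluated by \eqref{e:lln}.

For \eqref{e:i1}, expand
\[
R_k\cY=\big[\cX^*D\cX-\hat m(\cX^*g)^*\big]+\lambda\big[\cX^*D\theta-\hat m\ip{g,\theta}\big]\theta^*.
\]
Since $\E[(\xi^2-1)f']=q^{1/2}\E[\xi f'']$, the two $\hat m\hat m^*$ terms in the first bracket cancel, and that bracket is $\approx\bar b_k$. The second bracket is $\approx0$ by \eqref{e:stein}.

The first relation in \eqref{e:i2} is the adjoint of \eqref{e:stein}, together with $\ip{D\theta,\theta}\approx\E[\Theta^2f']$ and $\ip{D\hat m_k,\theta}\approx\E[\Theta ff']$. The first relation in \eqref{e:i3} follows from \eqref{e:stein} and $\ip{g,\hat m_k}\approx\E[ff'']$.

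For the two remaining relations, expand the products. The leading term is $\cX^*D^2\cX$, which is given by \eqref{e:ruleB}. The cross terms involve $\cX^*D^2\theta$ and $\cX^*Dg$ respectively, and these are multiples of $\hat m$ by \eqref{e:ruleA}. The last terms are multiples of $\theta\theta^*$ and $\hat m\hat m^*$ respectively.
\end{proof}

\subsection{Factorization}\label{ss:factor}

\begin{proof}[Proof of Proposition~\ref{p:free}]
Let $S$ be the weighted shift, $(Sv)_k=\rho_1^{-1}v_{k-1}$. Let $\bF$ and $\bR$ be block diagonal, with blocks $F_k=\cY D_k$ and $R_k$. By \eqref{e:Afree} and \eqref{e:i1},
\[
F_k+R_k\approx A_\free D_k-\hat m_{k-1}g_k^*,\qquad R_kF_{k-1}\approx\bar b_kD_{k-1}.
\]
Comparing with \eqref{e:M}, we obtain
\begin{equation}\label{e:factor}
\cM_\free\approx(I-S\bR)(I-S\bF).
\end{equation}
It therefore suffices to bound the inverse of each factor. Fix $\rho_2\in(\rho_*,\rho_1)$. A product of $j$ consecutive factors $J_k$, or $r_k$, or $r_k^2$, has norm at most $C\rho_2^j$. Below, $\omega_L$ denotes an error that is arbitrarily small with high probability, once $\eta$ is small enough depending on $L$.

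Let $u_0$ be a unit vector and let $u_j=D_{k+j}\cY u_{j-1}$. The two relations in \eqref{e:i2} give
\[
\|\pi_{k+j}u_j\|\le C\rho_2^j+\omega_L,\qquad
\|u_j\|\le r_{k+j}\|u_{j-1}\|+C\|\pi_{k+j-1}u_{j-1}\|+\omega_L.
\]
Hence $\|u_j\|\le C(j+1)\rho_2^j+\omega_L$. The same bound follows for any product of $j$ consecutive $F_k$.

Now let $u_j=R_{k-j+1}^*u_{j-1}$ instead. Since $\hat m_{i-2}=\hat m_i$, the first relation in \eqref{e:i3} gives $\hat m_{i-2}^*R_i^*\approx r_i^2\hat m_{i-1}^*$. Together with the second relation, this gives
\[
\|\hat m_{k-j-1}^*u_j\|\le C\rho_2^j+\omega_L,\qquad
\|u_j\|\le r_{k-j+1}\|u_{j-1}\|+C\|\hat m_{k-j}^*u_{j-1}\|+\omega_L.
\]
So products of $j$ consecutive $R_k$ also have norm at most $C(j+1)\rho_2^j+\omega_L$.

The operators $S\bF$ and $S\bR$ are nilpotent. Summing the Neumann series, the inverse of each factor in \eqref{e:factor} has norm at most
\[
C\sum_{j\ge0}(j+1)(\rho_2/\rho_1)^j+\omega_L.
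\]
The series converges and does not depend on $L$. The claim follows for small $\eta$.
\end{proof}

\section{First moment conditional on AMP}\label{s:mmt}

We now return from the free model to $W$.
\begin{itemize}
\item In \S\ref{ss:count} we bound the conditional expected number of bad slope patterns.
\item In \S\ref{ss:contr} we deduce Theorem~\ref{t:contr}.
\item In \S\ref{ss:main} we prove Theorem~\ref{t:main}.
\end{itemize}

\subsection{Counting bad patterns}\label{ss:count}
We use the following result. The original has a parameter $\sigma_*\le v$ in place of the last $v$.

\begin{thm}[{\cite[Thm.~2.1]{BBvH}}]\label{t:bbvh}
Let $H=H_0+\sum_\nu\zeta_\nu H_\nu$, with deterministic $d\times d$ Hermitian matrices $H_0,H_\nu$ and i.i.d.\ standard gaussians $\zeta_\nu$. Let $H_\free=H_0\otimes1+\sum_\nu H_\nu\otimes(l_\nu+l_\nu^*)$. Let $\sigma^2=\|\sum_\nu H_\nu^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $H$. There is an absolute constant $C_0$ such that for every $u\ge0$, with probability at least $1-e^{-u^2}$, each eigenvalue of $H$ lies within distance
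\[
C_0\big\{(v\sigma)^{1/2}(\log d)^{3/4}+vu\big\}
\]
of the spectrum of $H_\free$.
\end{thm}

\begin{dfn}
An \textbf{$\epsilon$-pattern} is a sequence $\bD=(D_1,\ldots,D_T)$ of diagonal matrices, with $\|D_k\|\le\max_i\sup|\bar f_i'|$, for which there is a set $E\subseteq[N]$ of size at most $\epsilon N$ as follows. Outside $E$, each $D_k$ agrees with $\hat D_k$. On $E$, its entries lie in $\epsilon\mathbb Z$. The pattern is \textbf{bad} if $\|\cM(\bD)^{-1}\|>2K$, where $K$ is from Proposition~\ref{p:free}. Let $\mathcal N$ be the number of bad $\epsilon$-patterns.
\end{dfn}

\begin{ppn}[conditional first moment]\label{p:mmt}
For every $L$ there is $c_L>0$ such that the following holds for all small enough $\epsilon$, depending on $L$. If the iteration is $\epsilon^2$-settled, then with high probability
\[
\E(\mathcal N\,|\,\FF)\le e^{-c_LN}.
\]
\end{ppn}

\begin{proof}
The set of $\epsilon$-patterns is $\FF$-measurable. Its size is at most $\exp\{C_LN\epsilon\log(1/\epsilon)\}$, and each pattern is $C\epsilon^{1/2}$-typical. We work on the $\FF$-measurable event of Proposition~\ref{p:free}. Fix a pattern, and apply Theorem~\ref{t:bbvh} conditionally on $\FF$ to
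\[
H=\begin{pmatrix}0&\cM\\ \cM^*&0\end{pmatrix}.
\]
The spectrum of $H_\free$ avoids $(-1/K,1/K)$.

The random part of $H$ is a sum of at most $2T$ terms $U\tilde WV$, with $\|U\|\|V\|\le C$. For any matrix $Q$, the variance of $\tr(QU\tilde WV)$ is at most $2\|U\|^2\|V\|^2\|Q\|_{\mathrm{HS}}^2/N$. Hence $v\le C_LN^{-1/2}$, and similarly $\sigma\le C_L$. These bounds do not depend on $t$ or $\epsilon$.

Take $u=(2c_LN)^{1/2}$, with $c_L$ so small that $C_0vu\le1/(4K)$. The other error term is $O(N^{-1/4}(\log N)^{3/4})$. So for large $N$ the pattern is bad with conditional probability at most $e^{-2c_LN}$. Summing over patterns gives the claim, as soon as $C_L\epsilon\log(1/\epsilon)\le c_L$.
\end{proof}

\subsection{Local contraction}\label{ss:contr}
Theorem~\ref{t:contr} follows, with $\epsilon_0=\epsilon^2/2$, from Lemma~\ref{l:settle} and the next statement.

\begin{ppn}\label{p:contr}
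For $\rho\in(\rho_*,1)$ there are $L$ and $\epsilon>0$ as follows. If the iteration is $\epsilon^2$-settled, then with high probability $\Psi^L$ is $\rho^{2L}$-Lipschitz on the ball $\mathcal B$ of radius $\epsilon^2$ around $\hat s$.
\end{ppn}

\begin{proof}
Take $\rho_1\in(\rho_*,\rho)$ in \eqref{e:M}. By Proposition~\ref{p:mmt} and Markov's inequality, with high probability there is no bad pattern.

Let $(z_2,z_1)$ and $(\tilde z_2,\tilde z_1)$ be any two points of $\mathcal B$. Continue both to time $T$ using the maps \eqref{e:Phi}. By Lemma~\ref{l:avg}(d), all $z_k$ and $\tilde z_k$ lie within $C_L\epsilon^2$ of $\hat z_k$. Let $v_k=z_k-\tilde z_k$ and
\[
\tilde D_k=\diag\int_0^1\bar f_k'(\tilde z_k+\tau v_k)\,d\tau,\qquad
\tilde g_k=\int_0^1\bar f_k''(\tilde z_k+\tau v_k)\,d\tau.
\]
For $2\le k<T$ we have exactly
\begin{equation}\label{e:diff}
v_{k+1}=\big(A\tilde D_k-\bar f_{k-1}(\tilde z_{k-1})\,\tilde g_k^*\big)v_k-\ip{\bar f_k'(z_k)}\,\tilde D_{k-1}v_{k-1}.
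\end{equation}
The quantities $\tilde g_k$, $\bar f_{k-1}(\tilde z_{k-1})$, $\ip{\bar f_k'(z_k)}$ and $\tilde D_k\one$ lie within $C_L\epsilon^2$ of $g_k$, $\hat m_{k-1}$, $\bar b_k$ and $\hat D_k\one$ respectively.

Let $E$ be the set of coordinates at which some $\tilde D_k$ differs from $\hat D_k$ by more than $\epsilon$. By Chebyshev's inequality, $|E|\le C_L\epsilon^2N\le\epsilon N$. Replace $\tilde D_k$ by $\hat D_k$ outside $E$, and round its entries towards zero on $E$. This gives an $\epsilon$-pattern $\bD$ with $\|D_k-\tilde D_k\|\le\epsilon$ in operator norm.

Put $w_k=\rho_1^{-k}v_k$. By \eqref{e:diff}, the components $k\ge3$ of $\cM(\bD)w$ have total norm at most $C_L\epsilon\|w\|$. The first two components have norm at most $C\|(v_2,v_1)\|$. Since $\bD$ is not bad,
\[
\|w\|\le2K\big(C\|(v_2,v_1)\|+C_L\epsilon\|w\|\big).
\]
For small $\epsilon$ it follows that $\|(v_T,v_{T-1})\|\le4CK\rho_1^{2L}\|(v_2,v_1)\|$. Neither $C$ nor $K$ depends on $L$. We first choose $L$ with $4CK\rho_1^{2L}\le\rho^{2L}$, and then choose $\epsilon$.
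\end{proof}

\subsection{Conclusion of the main theorem}\label{ss:main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $L$, $\epsilon$ and $\mathcal B$ from Proposition~\ref{p:contr}. In this proof $C_L$ may also depend on $C_f$ and $\rho_0$. Let $\delta$ be small compared with $\epsilon^2$, depending on $L$. By Lemma~\ref{l:settle}, choose an even $t$ at which the iteration is $\delta$-settled and $\rho_0^t\le\delta$.

By Lemma~\ref{l:avg}(d), $\|\Psi^L\hat s-\hat s\|\le C_L\delta$. So $\Psi^L$ is a contraction of $\mathcal B$ into itself. It has a unique fixed point $s^\star=(z_0^\star,z_1^\star)$ in $\mathcal B$, and $\|s^\star-\hat s\|\le C_L\delta$. The point $\Psi s^\star$ also lies in $\mathcal B$ and is fixed by $\Psi^L$, so $\Psi s^\star=s^\star$. This is the pair of equations in the theorem. In the stationary case the same argument applies to $\Phi_0s^\star$, and gives $z_0^\star=z_1^\star$.

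Let $s_k=(z^k,z^{k-1})$ for even $k$. By Assumption~\ref{a:reg}, whenever $s_k\in\mathcal B$,
\[
\|s_{k+2L}-s^\star\|\le\rho^{2L}\|s_k-s^\star\|+C_L\rho_0^k.
\]
By induction, $s_{t+2Lj}$ stays within $C_L\delta$ of $\hat s$ for all $j$. Since $\rho_0<\rho$, its distance to $s^\star$ is at most a constant times $\rho^{2Lj}$. The intermediate times are handled by the Lipschitz bound on the $\Phi_i$, and the times $k\le t$ by Lemma~\ref{l:se}. This proves \eqref{e:conv}.

We have also shown that $\|z^k-\hat z_k\|\le C_L\delta$ for all $k\ge t$. The empirical law of $(\hat z_k,y)$ converges to that of $(\bar Z_k,Y)$. That law is close to the law of $(Z_k,Y)$ for all $k\ge t$, once $t$ is large. Lemma~\ref{l:se} covers $k\le t$. As $\delta$ can be taken arbitrarily small with $L$ fixed, \eqref{e:unif} follows.
\end{proof}

\section{Applications}\label{s:app}

We treat the SK model in \S\ref{ss:sk}, synchronization in \S\ref{ss:z2}, and regression in \S\ref{ss:reg}. The first needs a variant of Proposition~\ref{p:free}, because the Onsager coefficient in \eqref{e:bolt} is deterministic.

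\subsection{The Sherrington--Kirkpatrick model}\label{ss:sk}

\begin{proof}[Proof of Corollary~\ref{c:sk}]
Take $\lambda=0$, $\theta=0$ and $f_0=\beta q^{1/2}$. For $k\ge1$ take $f_k(z)=f(z)=\beta\tanh(h+z)$. Then $\mu^k=m^k/\beta$ is the iteration with $\|\mu^k\|^2$ in the Onsager term. State evolution is constant, with $q_k=\beta^2q$. We have $r^2=\beta^2\E\cosh^{-4}(h+\beta q^{1/2}\xi)$ and $J=\diag(0,\gamma)$, where
\[
\gamma=\E[f'^2+ff'']=\frac{\E[(\xi^2-1)f^2]}{2\,\E f^2}.
\]
We claim that
\begin{equation}\label{e:gamma}
-1/4\le\gamma\le r^2.
\end{equation}
The upper bound holds because $ff''\le0$. For the lower bound, view $f^2$ as a function of $\xi$. It is increasing on $[0,\infty)$, so $\E[(\xi^2-1)f^2;\xi>0]\ge0$ by Chebyshev's association inequality. Its value at $-x$ is at most its value at $x$, for $x\ge0$. Hence
\[
\E[(\xi^2-1)f^2;\xi<0]\ge-\E[f^2;\xi<0]\ge-\tfrac12\E f^2.
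\]
This proves \eqref{e:gamma}. So if $r<1$, Theorem~\ref{t:main} applies to this version of the iteration.

\medskip\noindent\emph{Deterministic Onsager coefficient.}
The iteration \eqref{e:bolt} has $\bar b=\beta(1-q)$ in place of $b_k$. Since $\E f'(Z_k)=\bar b$ for every $k\ge1$, Section~\ref{s:cond} is unchanged. In \eqref{e:M} and \eqref{e:diff} the terms containing $g$ disappear. Section~\ref{s:mmt} then applies as written, once we reprove Proposition~\ref{p:free} for some $\rho_1<1$.

Now $R_k=\cX^*D_k$ and $F_k=\cX D_k$. By \eqref{e:ruleB} and \eqref{e:stein},
\[
R_k\cX\approx\bar b+c\,\hat m\hat m^*,\qquad R_k\hat m\approx\gamma\hat m,\qquad \hat m^*D_k\cX\approx\gamma\hat m^*,
\]
where $c=\E f'''$. Write $\bD$ also for the block diagonal matrix with blocks $D_k$. In place of \eqref{e:factor} we get
\[
\cM_\free\approx\cM_0-c\,\hat mS^2\hat m^*\bD,\qquad \cM_0=(I-S\bR)(I-S\bF).
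\]
Products of the operators $D_k\cX=R_k^*$ are bounded as in \S\ref{ss:factor}, using \eqref{e:i2}. So $\cM_0^{-1}$ is bounded uniformly in $L$ when $\rho_1>\max\{r,|\gamma|\}$. The relations above also give
\[
(I-S\bR)\hat m\approx\hat m(I-\gamma S),\qquad \hat m^*\bD(I-S\bF)\approx(I-\gamma S)\hat m^*\bD.
\]
Therefore $\hat m^*\bD\cM_0^{-1}\hat m\approx c'(I-\gamma S)^{-2}$, where $c'=\E[f^2f']$. By the Woodbury formula, it remains to bound the inverse of
\[
I-cc'S^2(I-\gamma S)^{-2}=(I-\gamma S)^{-2}(I-\chi_+S)(I-\chi_-S),\qquad \chi_\pm=\gamma\pm(cc')^{1/2}.
\]
That inverse is bounded uniformly in $L$ when also $\rho_1>|\chi_\pm|$.

Differentiating $\tanh$ gives $c=-2\gamma/\beta$ and $c'=\beta(r^2-\gamma)/2$, so $cc'=-\gamma(r^2-\gamma)$. If $\gamma\ge0$, then $|\chi_\pm|^2=\gamma r^2<1$. If $\gamma<0$, then \eqref{e:gamma} gives $|\chi_\pm|\le(1+\sqrt5)/4<1$. So a suitable $\rho_1<1$ exists.

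\medskip\noindent\emph{Beyond the AT line.}
For either iteration, Lemma~\ref{l:se} and \eqref{e:lln} show that $\|m^k-m^{k-1}\|^2$ converges in probability to a constant $d_k$. We have $d_1>0$ and $d_{k+1}=\psi(d_k)$. Here $\psi(d)$ is the left side of \eqref{e:herm}, for $\phi(\xi)=f(\beta q^{1/2}\xi)$ and $d=2\beta^2q(1-\varrho)$. The function $\psi$ is positive for $d>0$, and $\psi(d)/d\to r^2$ as $d\downarrow0$. If $r>1$, then $d_k$ cannot tend to zero. This rules out geometric convergence.
\end{proof}

\subsection{\texorpdfstring{$\mathbb Z_2$}{Z2}-synchronization}\label{ss:z2}
The spectral start is that of \cite{MoV}. We approximate it by a linear AMP iteration, a device taken from \cite{MV}.

\begin{proof}[Proof of Corollary~\ref{c:z2}]
Conjugating by $\diag\theta$, we may assume $\theta=\one$. For $\kappa>0$ let $\tau=\tanh(\kappa+\kappa^{1/2}\xi)$. It is standard that $\E\tau^{2j-1}=\E\tau^{2j}$. Also $1-\E\tau$ is the minimum mean square error for a random sign in gaussian noise at signal-to-noise ratio $\kappa$. So $\E\tau$ increases with $\kappa$, and $\E\tau\ge\kappa/(1+\kappa)$ by comparison with the best linear estimator.

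It follows that state evolution with $f=\lambda\tanh$ preserves the relation $\lambda\alpha=q=\kappa$, and maps $\kappa$ to $\lambda^2\E\tau$. Started from $\kappa_0=\lambda^2-1$, the sequence $\kappa_j$ increases to a limit $\bar\kappa\ge\lambda^2-1$. At the limit put $p=\lambda^2\E[\tau^2(1-\tau^2)]>0$. Then
\[
r^2+p=\lambda^2\E[1-\tau^2]=\lambda^2-\bar\kappa\le1,\qquad
J=\begin{pmatrix}r^2+p&-2p/\lambda\\ \lambda p&r^2-2p\end{pmatrix}.
\]
The eigenvalues of $J$ are $r^2$ and $r^2-p$. So $\rho_*<1$.

Fix a large even $s$. Consider the auxiliary iteration \eqref{e:amp} with $f_0=(\lambda^2-1)/\lambda$, with $f_k(z)=z/\lambda$ for $1\le k<s$, and with $f_k=\lambda\tanh$ for $k\ge s$. In the linear phase $\lambda\alpha_k=\lambda^2-1$, and $q_k$ tends to $\lambda^2-1$. Apply Lemmas~\ref{l:settle} and \ref{l:avg}(d) to the purely linear iteration, for which $r=1/\lambda<1$. Up to errors $\omega(1/s)+o(1)$, they give
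\[
z^{s-1}=z^s,\qquad \|z^s\|^2=\lambda^2(\lambda^2-1),\qquad Az^s=(\lambda+1/\lambda)z^s.
\]
The top eigenvalue of $A$ is $\lambda+1/\lambda+o(1)$, and all the others are at most $2+o(1)$; see \cite{BGN}. Hence $(z^s,m^{s-1})$ is within $\omega(1/s)+o(1)$ of the spectral start, up to a sign. The sign does not matter, because the iteration is odd.

Take $L,\epsilon,\delta$ as in \S\ref{ss:main}, for $\bar f=\lambda\tanh$. For each fixed $j\ge0$, the auxiliary state evolution $(\lambda\alpha_{s+j-1},q_{s+j-1})$ tends to $(\kappa_j,\kappa_j)$ as $s\to\infty$. By Lemma~\ref{l:settle}, we can therefore fix an even $j$ such that the auxiliary iteration is $\delta$-settled at time $s+j$ for all large $s$. Now take $s$ so large that the spectral iteration at time $j$ is within $\delta$ of the auxiliary one at time $s+j$. It then lies in $\mathcal B$, and converges geometrically to $s^\star$ by the argument of \S\ref{ss:main}.
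\end{proof}

\subsection{Linear regression}\label{ss:reg}
Let $\eta_k(u)$ be the posterior mean of a variable drawn from the prior, given that its sum with independent $N(0,\tau_k^2)$ noise equals $u$. Let $\mmse(\tau_k^2)$ be its mean square error. The noise levels are given by
\[
\tau_0^2=\sigma^2+\E[(x_\circ)_1^2]/a,\qquad \tau_{k+1}^2=\sigma^2+\mmse(\tau_k^2)/a.
\]
Bayes AMP \cite{DMM,BM} starts from $\hat x^0=0$ and $\varrho^0=Gx_\circ+w$. With $u^k=\hat x^k+G^{\mathsf T}\varrho^k$, it sets
\begin{equation}\label{e:bayes}
\hat x^{k+1}=\eta_k(u^k),\qquad
\varrho^{k+1}=Gx_\circ+w-G\hat x^{k+1}+\frac1M\sum_{i\le p}\eta_k'(u^k_i)\,\varrho^k.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:reg}]
We use the standard embedding of a rectangular matrix in a symmetric one; see \cite{JM,BMN}. Let $N=M+p$ and $\kappa=(N/M)^{1/2}$. Split $[N]$ into $M$ row indices and $p$ column indices, and realize $G$ as $\kappa$ times the row--column block of $W$. Let the side information record the type of each index, the value $\kappa$, and the corresponding entry of $w$ or $x_\circ$. Take $\lambda=0$, $\theta=0$ and
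\[
f_0=\kappa x_\circ\one_{\rm col},\qquad
f_{2k+1}=\kappa(w+z)\one_{\rm row},\qquad
f_{2k+2}=\kappa\big(x_\circ-\eta_k(x_\circ+z)\big)\one_{\rm col}.
\]
Substituting in \eqref{e:amp} shows that $m^{2k}=\kappa(x_\circ-\hat x^k)\one_{\rm col}$ and $m^{2k+1}=\kappa\varrho^k\one_{\rm row}$. Also $q_{2k+1}=\tau_k^2$.

The sequence $\tau_k^2$ decreases strictly to a limit $\bar\tau^2\ge\sigma^2$. Let $\eta$ be the corresponding posterior mean. At odd steps $r_1=1$ and $J_1=\diag(0,1)$. At even steps $\E[ff'']=0$, because $\eta$ is a conditional expectation. So $J_0=\diag(0,r_0^2)$, and
\[
r_0^2=\frac{\E\eta'^2}{a}=\frac{\mmse'(\bar\tau^2)}{a}.
\]
The last equality holds because $\bar\tau^2\eta'$ is the posterior variance, and the derivative of the error with respect to $1/\tau^2$ is minus the mean square of that variance \cite{GWSV}.

The smooth function $\Gamma(v)=v-\mmse(v)/a$ equals $\sigma^2$ at $\bar\tau^2$, and exceeds $\sigma^2$ at each $\tau_k^2$. Hence $1-r_0^2=\Gamma'(\bar\tau^2)\ge0$. Equality makes $\sigma^2$ a critical value of $\Gamma$, which by Sard's theorem happens only for a null set of $\sigma$. For all other $\sigma$, Assumption~\ref{a:stab} holds and $\tau_k$ converges geometrically.

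Finally, the derivatives of $\eta_k$ are posterior cumulants times powers of $\tau_k^{-2}$. They are bounded because the prior has compact support. For the same reason, the derivatives of $\eta_k(u)$ and $\eta_k'(u)$ with respect to $\tau_k$ are $O(1+|u|)$. So Assumption~\ref{a:reg} holds, and Theorem~\ref{t:main} applies conditionally on $x_\circ$ and $w$.
\end{proof}

\end{document}
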